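\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\RR{{\mathbb R}}
\def\dimH{\dim_{\mathcal H}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\title{\sc On the singular set of extremal solutions for elliptic
problems with singular or superlinear nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the singular set $\Sigma$ of the extremal solution of
$-\Delta u=\la K(x)f(u)$ in $\Omega\subset\RR^N$, $u=0$ on $\partial\Omega$,
where $K$ is positive and continuous and $f$ is an arbitrary positive,
nondecreasing, convex nonlinearity, either superlinear or singular at a
finite level. In the superlinear case we prove that $\Sigma$ has
codimension at least six, and that six is the best constant valid in all
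dimensions. In particular the bound $\dimH\Sigma\le N-10$, known for the
exponential, fails for every $N\ge11$, even with $K$ uniformly close to $1$.
For nonintegrable singular nonlinearities the best constant is four.
When $K$ is constant, a universal estimate for the Hessian of stable solutions
improves both bounds. The proofs rely on a growth restriction that a
singular branch imposes on $f$, on a two-point maximum principle, and on a
Cantor type construction.
\end{abstract}

\section{Introduction and the main results}

Equations with a singular absorption term $g(v)$, where $g(0^+)=+\infty$,
occur in catalysis, in models of electrostatic membranes and in the theory
of singular minimal surfaces (see \cite{egg,mea}). Their solvability is
governed by the possibility that $v$ reaches zero. Ghergu and R\u adulescu
\cite{gr} considered
$-\Delta v+K(x)g(v)+|\nabla v|^a=\la f(x,v)$ with zero boundary data. For
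$K>0$ they showed that there is no classical solution if
$\int_0^1g=+\infty$, and that otherwise solutions exist above a threshold
value of $\la$. It is natural to ask how large the zero set of a solution can be
when such a threshold is reached. We study this question for the model equation
$\Delta v=\la K(x)g(v)$, without convection or source, with a boundary value
$T>0$. The substitution $u=T-v$ puts it in the same form as the Gelfand
problem, and we treat the two together.

Let $\Omega\subset\RR^N$ ($N\ge3$) be a smooth bounded domain and let
$0<T\le+\infty$. We consider the problem
$$
\left\{\begin{array}{ll}
-\Delta u=\la K(x)f(u)\quad&\mbox{in }\Omega,\\
0<u<T&\mbox{in }\Omega,\\
u=0&\mbox{on }\partial\Omega,
\end{array}\right.\eqno(1)_\la
$$
where $\la>0$ and $K\in C(\overline\Omega)$ is positive. Throughout the paper

\medskip\noindent
$(f1)\qquad f\in C^3[0,T)$ is positive, nondecreasing and convex,

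\medskip\noindent
and one of the following conditions holds:

\medskip\noindent
$(f2)\qquad T=+\infty$ and $\lim_{t\to\infty}f(t)/t=+\infty$;

\medskip\noindent
$(f3)\qquad T<+\infty$ and $\int_0^Tf(t)\,dt=+\infty$.

\medskip\noindent
Condition $(f3)$ is the strong singularity condition of \cite{gr} for
$g(s)=f(T-s)$. In both cases $f(t)$ and $f'(t)$ tend to $+\infty$ as $t\to T$.

A solution is \emph{regular} if $\max u<T$; it then belongs to
$W^{2,p}(\Omega)$ for all $p<\infty$. It is \emph{stable} if
\begin{equation}\label{stab}
Q(\xi):=\int_\Omega\big(|\nabla\xi|^2-\la Kf'(u)\xi^2\big)\,dx\ge0
\quad\mbox{for all }\xi\in H_0^1(\Omega).
\end{equation}
We use the following classical facts (see \cite{bv,dup,egg}). There is
$\la^*\in(0,\infty)$ such that $(1)_\la$ has a minimal regular solution
$u_\la$ for $\la<\la^*$ and no regular solution for $\la>\la^*$. The
functions $u_\la$ are stable, bounded in $L^1(\Omega)$, and increasing and
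continuous in $\la$ with respect to the uniform norm. The \emph{extremal
solution} and its \emph{singular set} are
$$
u^*(x)=\lim_{\la\nearrow\la^*}u_\la(x),\qquad
\Sigma=\{x\in\Omega:\ u^*(x)=T\}.
$$

Brezis \cite{bre} raised several questions on the singularities of $u^*$.
For constant $K$, Cabr\'e, Figalli, Ros-Oton and Serra \cite{cfrs} proved that
$\Sigma$ is empty under $(f2)$ when $N\le9$. For $f(t)=e^t$ one has
$\dimH\Sigma\le N-10$ (Wang \cite{wang}). This bound holds for every $K$, since the
argument of Crandall and Rabinowitz \cite{cr} gives $e^{qu^*}\in H^1$ for
$q<2$, and Lemma \ref{size} below applies. In the singular case, Meadows
\cite{mea} obtained the bound $N-4-2\sqrt2$ for $g(s)=1/s$, and Bruera and
Cabr\'e \cite{bc} proved regularity for $N\le6$ under a condition on
$ff''/f'^2$. These results suggest that the codimension of $\Sigma$
should be at least ten under $(f2)$ and at least seven under $(f3)$.

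For general $f$ no monotonicity formula is known, and so dimension reduction
is not available. The best result so far is due to Figalli and Franceschini
\cite{ff}, for constant $K$. They prove that $\Sigma$ is closed and that
$\mathcal H^{N-2}(\Sigma)=0$. Under additional hypotheses on $f$ they
obtain $\dimH\Sigma\le N-2q_f$ with an explicit $q_f\ge1$, and they
conjecture that this cannot be improved in general. If moreover
$\log f/\log f'$ has a limit, they deduce the bounds $N-6$ under $(f2)$ and
$N-4$ under $(f3)$.

Our first result gives the last two bounds with no additional hypothesis,
and for every potential. A negative bound on $\dimH\Sigma$ means that
$\Sigma$ is empty.

\begin{theorem}\label{th1}
We have $f(u^*)\in H^1(\Omega)$. Moreover, $\dimH\Sigma\le N-6$ under $(f2)$,
and $\dimH\Sigma\le N-4$ under $(f3)$.
\end{theorem}

For constant $K$ we can go further, by means of an estimate that is
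independent of the nonlinearity.

\begin{theorem}\label{th2}
Let $1\le q<1+\sqrt{2/N}$. If $u\in C^2(\overline B_1)$, $0\le u<T$, is a
stable solution of $-\Delta u=f(u)$ in $B_1$, then there is a function
$h\ge|D^2u|^q$ such that
$$
\|h\|_{H^1(B_{1/2})}\le C(N,q)\,\|u\|_{L^1(B_1)}^q .
$$
Consequently, if $K$ is constant, then $u^*\in W^{2,p}_{\rm loc}(\Omega)$ for
all $p<\frac{2N}{N-2}\big(1+\sqrt{2/N}\big)$, and
$$
\dimH\Sigma\le N-6-4\sqrt{2/N}\ \mbox{ under }(f2),\qquad
\dimH\Sigma\le N-4-2\sqrt{2/N}\ \mbox{ under }(f3).
$$
\end{theorem}

Under $(f2)$ this improves the bound $N-2q_f$ for every $f$ with $q_f\le3$.
Our last result shows that the codimensions ten and seven fail for
continuous potentials.

\begin{theorem}\label{th3}
Let $\Omega$ be the unit ball and let $\ep>0$. Assume that either
$$
\mbox{\rm(i)}\quad N\ge11\quad\mbox{and}\quad
0<d<N-6-\frac{8}{\sqrt{N-1}-1},
$$
or
$$
\mbox{\rm(ii)}\quad N\ge7\quad\mbox{and}\quad
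0<d<N-4-\frac{4}{\sqrt{N-1}-1}.
$$
Then there exist a smooth $f$ satisfying $(f1)$, together with $(f2)$ in case
{\rm(i)} and $(f3)$ in case {\rm(ii)}, and $K\in C(\overline\Omega)$ with
$|K-1|\le\ep$, such that $\Sigma$ is a Cantor set with $\dimH\Sigma\ge d$.
Furthermore, $u^*\in H^2(\Omega)$, $K=1$ on $\Sigma$, and $K$ is smooth
outside $\Sigma$.
\end{theorem}

The upper limit in (i) exceeds $N-10$ for every $N\ge11$, and the one in (ii)
exceeds $N-4-2\sqrt2$ for every $N\ge7$. Letting $N\to\infty$, we see that
\emph{six and four are the optimal constants in Theorem \ref{th1}}.
We do not determine the optimal bound in a fixed dimension. We also do not know
whether the bound $N-10$ holds for constant or H\"older continuous $K$.
Theorem \ref{th3} shows that a proof of it cannot be stable under small
continuous perturbations of $K$.

Section 2 contains a criterion that converts Sobolev regularity of $f(u^*)$
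into a bound on $\Sigma$. The three theorems are proved in Sections 3, 4 and 5.

\section{A criterion for the size of the singular set}

We write $\av{\varphi}{B}$ for the mean value of $\varphi$ over $B$, and we set
$b=2$ under $(f2)$ and $b=1$ under $(f3)$.

\begin{lem}\label{size}
Let $q\ge1$. If $f(u^*)^q\le h$ for some $h\in H^1_{\rm loc}(\Omega)$, then
$\dimH\Sigma\le N-2-2qb$.
\end{lem}

\noindent{\bf Proof.} Fix $x\in\Sigma$ and $0<a<b$. We claim that
\begin{equation}\label{growth}
\limsup_{r\to0}\,r^a\av{f(u^*)}{B_r(x)}=+\infty .
\end{equation}
Suppose that $\av{f(u^*)}{B_r(x)}\le Cr^{-a}$ for small $r$. The mean value
formula for $u_\la$ and monotone convergence give
$$
u^*(x)=\av{u^*}{\partial B_r(x)}
+\frac{\la^*}N\int_0^r s\,\av{Kf(u^*)}{B_s(x)}\,ds ,
$$
so that $u^*(x)\le\av{u^*}{B_r(x)}+Cr^{2-a}$. This is impossible if
$T=+\infty$. If $T<+\infty$, Jensen's inequality yields
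$f(T-Cr^{2-a})\le Cr^{-a}$, that is, $f(T-s)\le Cs^{-a/(2-a)}$ for small $s$.
Since $a<1$, this contradicts $(f3)$. The claim follows.

Set $m=N-2-2qa$. If $\int_{B_r(x)}|\nabla h|^2\le Cr^m$ for all small $r$, then
Poincar\'e's inequality on dyadic balls gives $\av{h}{B_r(x)}\le Cr^{-qa}$. By
Jensen's inequality this contradicts \eqref{growth}. Hence
$$
\limsup_{r\to0}\,r^{-m}\int_{B_r(x)}|\nabla h|^2=+\infty
\quad\mbox{for all }x\in\Sigma .
$$
If $m\le0$, it follows that $\Sigma$ is empty. If $m>0$, then
$\mathcal H^m(\Sigma)=0$ by \cite[\S2.4.3]{eg}. We conclude by letting
$a\nearrow b$.\qed

\section{Proof of Theorem \ref{th1}}

If $\sup_\la\max u_\la<T$, then $u^*$ is regular and there is nothing to prove.
We therefore assume that $\max u_\la\to T$. Then \emph{every} level close to $T$ is
the maximum of some $u_\la$ with $\la\ge\la^*/2$. This fact restricts $f$: its
derivative must double whenever $f$ increases by a large fixed factor.
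A condition of this type is one of the hypotheses in \cite{ff}.

\begin{lem}\label{double}
There exist $C>0$ and $t_0<T$ such that $f(t)\le Cf(s)$ whenever
$t_0<t<T$ and $f'(s)=f'(t)/2$.
\end{lem}

\noindent{\bf Proof.} Choose $\la\ge\la^*/2$ and $x_0$ such that $u=u_\la$ satisfies
$\max u=u(x_0)=t$. Put
$$
\rho=f'(t)^{-1/2},\qquad V=\la Kf'(u),\qquad E=\{u>s\}.
$$
If $t_0$ is close to $T$, then $\rho$ is small and $s>0$, so that
$E\subset\subset\Omega$. We have $0\le V\le C\rho^{-2}$ in $\Omega$ and
$V\ge c\rho^{-2}$ in $E$. All constants below are independent of $t$.

\smallskip
{\it Step 1. If $\xi\in H_0^1(\Omega)$ vanishes outside $E$, then}
\begin{equation}\label{gap}
\int_\Omega\xi^2\le C\rho^2Q(\xi).
\end{equation}
Let $\psi>0$ be the first Dirichlet eigenfunction of $-\Delta-V$. Its
eigenvalue lies between $0$ and the first eigenvalue of $-\Delta$. Hence
$|\Delta\psi|\le C\rho^{-2}\psi$ and
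$Q(\xi)\ge\int\psi^2|\nabla(\xi/\psi)|^2$.

Let $B\subset\Omega$ be a ball of radius $A\rho$, and let $B'$ be the concentric
ball of half the radius. A cutoff function in \eqref{stab} gives
$c\rho^{-2}|E\cap B'|\le C(A\rho)^{N-2}$. We fix $A>1$ so large that this forces
$|E\cap B'|\le|B'|/2$. Let $\delta\in(0,1)$, and suppose that
${\rm dist}(B,\partial\Omega)\ge\delta\rho$. Then
$\sup_B\psi\le C_\delta\inf_B\psi$ by Harnack's inequality. Since $\xi/\psi$
vanishes on a fixed fraction of $B$, Poincar\'e's inequality gives
$$
\int_B\xi^2\le C_\delta\rho^2\int_B\psi^2|\nabla(\xi/\psi)|^2 .
$$
As $\Omega$ is smooth and $\rho$ is small, the set
$\Omega'=\{{\rm dist}(\cdot,\partial\Omega)>2\delta\rho\}$ can be covered by such
balls, with overlap bounded in terms of $N$, $A$ and $\delta$. Thus
$\int_{\Omega'}\xi^2\le C_\delta\rho^2Q(\xi)$. In the remaining strip, Hardy's
inequality for the distance to the boundary gives
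$$
\int_{\Omega\setminus\Omega'}\xi^2\le C\delta^2\rho^2\int_\Omega|\nabla\xi|^2
\le C\delta^2\Big(\rho^2Q(\xi)+\int_\Omega\xi^2\Big).
$$
We fix $\delta$ small and obtain \eqref{gap}.

\smallskip
{\it Step 2.} By convexity, $-\Delta f(u)\le Vf(u)$. Let $w=(f(u)-f(s))^+$ and
$\eta=e^{-\kappa|x-x_0|/\rho}$. Multiplying the inequality by $w\eta^2$, we find
$$
Q(w\eta)\le\int w^2|\nabla\eta|^2+f(s)\int Vw\eta^2 .
$$
Combined with \eqref{gap}, this yields
$\int w^2\eta^2\le C\kappa^2\int w^2\eta^2+Cf(s)\int w\eta^2$. We fix $\kappa>0$
small. By the Cauchy--Schwarz inequality,
$\int w^2\eta^2\le Cf(s)^2\int\eta^2\le Cf(s)^2\rho^N$.

Extend $w$ by zero. By Kato's inequality, $z=w+f(s)$ satisfies
$-\Delta z\le C\rho^{-2}z$ in $\RR^N$. The local maximum principle
\cite[Theorem 8.17]{gt} now gives
$f(t)=z(x_0)\le C\av{z^2}{B_\rho(x_0)}^{1/2}\le Cf(s)$.\qed

\medskip
We can now use the test function of Nedev \cite{ned}. Set $\tilde f=f-f(0)$ and
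$$
\Gamma(t)=\int_0^t\tilde ff'',\qquad
\Psi(t)=\int_0^tf'^2=\tilde f(t)f'(t)-\Gamma(t).
$$
For $t$ close to $T$ and $s$ as in Lemma \ref{double}, we have
\begin{equation}\label{Gam}
\Gamma(t)\ge\tilde f(s)\big(f'(t)-f'(s)\big)\ge cf(t)f'(t).
\end{equation}
Let $u=u_\la$. We take $\xi=\tilde f(u)$ in \eqref{stab} and multiply the
equation by $\Psi(u)$. This gives
\begin{equation}\label{nedev}
\la\int_\Omega Kf'(u)\tilde f(u)^2\le\int_\Omega|\nabla f(u)|^2
=\la\int_\Omega Kf(u)\Psi(u).
\end{equation}
Therefore $\int Kf(u)\Gamma(u)\le f(0)\int Kf'(u)\tilde f(u)$. By \eqref{Gam}, and
since $f(t)\to+\infty$, the integral $\int f(u)^2f'(u)$ is bounded independently of
$\la$. As $\Psi\le ff'$, the equality in \eqref{nedev} shows that
$\tilde f(u_\la)$ is bounded in $H_0^1(\Omega)$. Hence $f(u^*)\in H^1(\Omega)$,
and Lemma \ref{size} with $q=1$ completes the proof.\qed

\section{Proof of Theorem \ref{th2}}

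We use an analogue of the two-point function introduced by Andrews \cite{and}
for mean curvature flow, and we keep a gradient term in its differential inequality, as
Brendle does in \cite{bren}. The integration that follows is the one of
Schoen, Simon and Yau \cite{ssy}.

Let $v=-u$, $g(s)=f(-s)$ and $V=f'(u)$. Then $v\in C^4(B_1)$, $v\le0$,
$\Delta v=g(v)>0$, $g$ is convex and $V=-g'(v)\ge0$. We write $L=\Delta+V$ and
$r_0=1/20$. For $x\in B_{3/4}$, let $\mu(x)$ be the least number such that
\begin{equation}\label{touch}
v(x+k)\le v(x)+\nabla v(x)\cdot k+\tfrac12\mu(x)|k|^2
\quad\mbox{for all }|k|\le r_0 .
\end{equation}
By Taylor's formula,
\begin{equation}\label{mu}
\mu(x)=\max_{|e|=1,\ 0\le\ell\le r_0}\ 2\int_0^1(1-t)\,v_{ee}(x+t\ell e)\,dt .
\end{equation}
Thus $\mu$ is a maximum of functions that are uniformly bounded in $C^2$, and so it is
semiconvex. The matrix $P=\mu I-D^2v$ is nonnegative and has trace at most
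$N\mu$. Hence
\begin{equation}\label{P}
0\le P\le N\mu I,\qquad |D^2v|\le C\mu .
\end{equation}

\begin{lem}\label{kato}
There is $\Lambda=C(N)\|u\|_{L^1(B_1)}$ such that $w=\max\{\mu,\Lambda\}$ satisfies
$$
Lw\ge\frac2N\,\frac{|\nabla w|^2}{w}
$$
in the sense of distributions in $B_{3/4}$.
\end{lem}

\noindent{\bf Proof.} Put $r=r_0/16$ and choose a unit vector $e$ with
$\nabla v(x)=|\nabla v(x)|e$. Averaging \eqref{touch} over $k\in B_r(-re)$, we get
$$
u(x)+r|\nabla u(x)|\le C\|u\|_{L^1(B_1)}+2\mu(x)r^2 .
$$
If the maximum in \eqref{mu} is attained with $\ell=r_0$, then, since $v\le0$,
$$
\tfrac12\mu r_0^2\le u(x)+r_0|\nabla u(x)|\le C\|u\|_{L^1(B_1)}+\tfrac18\mu r_0^2 .
$$
We can therefore choose $\Lambda$ so that $\ell<r_0$ wherever $\mu>\Lambda$.

A semiconvex function is twice differentiable almost everywhere, and the singular
part of its Laplacian is nonnegative. So it suffices to prove the inequality at a
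point $x$ where $w$ is twice differentiable. If $w(x)=\Lambda$, then $w$ has a minimum
at $x$ and the inequality is clear. Otherwise $w=\mu$ near $x$, and there are two cases.

\smallskip
{\it Case 1: the maximum in \eqref{mu} is attained with $0<\ell<r_0$.} Choose
coordinates so that $x_1>0$ and $x+\ell e$ is the reflection $x^*$ of $x$ in the
hyperplane $\{x_1=0\}$. For $y$ near $x$, define $m$ by
$$
2y_1^2\,m(y)=n(y):=v(y^*)-v(y)+2y_1v_1(y).
$$
Then $m\le\mu$, with equality at $x$. Hence $\nabla m=\nabla\mu$ and $Lm\le L\mu$
at $x$. The convexity of $g$ gives
$$
Ln=g(v(y^*))-g(v(y))-g'(v(y))\big(v(y^*)-v(y)\big)+4v_{11}\ge4v_{11}.
$$
Since \eqref{touch} is an equality at the interior point $k=-2x_1e_1$, we have
$\nabla v(x^*)=\nabla v(x)-2\mu x_1e_1$. Differentiating $n$ at $x$, we obtain
$x_1\nabla m=-Pe_1$. Consequently, at $x$,
$$
2x_1^2Lm=Ln-8x_1m_1-4m\ge4v_{11}+8P_{11}-4\mu=4P_{11}.
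$$
By \eqref{P}, $x_1^2|\nabla m|^2=|Pe_1|^2\le N\mu P_{11}$, and the inequality follows.

\smallskip
{\it Case 2: the maximum is attained with $\ell=0$.} We may assume that
$\mu(x)=v_{11}(x)$, so that $Pe_1=0$ at $x$. Expanding \eqref{mu} to first order in
$\ell$ with $e=\pm e_1$, we find $v_{111}(x)=0$. For $a\perp e_1$, put
$e(y)=e_1+(y_1-x_1)a$. The function
$$
y\longmapsto\mu(y)|e(y)|^2-D^2v(y)\big(e(y),e(y)\big)
$$
is nonnegative and vanishes at $x$. Its gradient vanishes at $x$, which gives
$\nabla\mu=\nabla v_{11}$, and in particular $\nabla\mu\perp e_1$. Its Laplacian is
nonnegative at $x$, which gives
$$
\Delta\mu\ge\Delta v_{11}+4a\cdot\nabla\mu-2P(a,a).
$$
Now $\Delta v_{11}=g'(v)v_{11}+g''(v)v_1^2\ge-V\mu$ and $P(a,a)\le N\mu|a|^2$.
The choice $a=\nabla\mu/(N\mu)$ concludes the proof.\qed

\medskip
Let $\zeta\in C_c^\infty(B_{3/4})$ and $\varphi=w^{q-1}\zeta$. Stability, applied to
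$w\varphi$, and Lemma \ref{kato}, tested with $w\varphi^2$, yield
$$
\frac2N\int w^{2q-2}|\nabla w|^2\zeta^2\le\int w^2|\nabla\varphi|^2
=\int\big|(q-1)w^{q-1}\zeta\nabla w+w^q\nabla\zeta\big|^2 .
$$
Since $(q-1)^2<2/N$, it follows that
$\int\zeta^2|\nabla w^q|^2\le C\int w^{2q}|\nabla\zeta|^2$. The same is true for every
exponent in $[1,q]$. Using the exponents $\min\{q,(N/(N-2))^i\}$, $i\ge0$, and Sobolev's
inequality, we obtain after finitely many steps
\begin{equation}\label{wq}
\|w^q\|_{H^1(B_{1/2})}\le C\|w\|_{L^2(B_{3/4})}^q .
\end{equation}

It remains to estimate the right-hand side. Let $\pi$ be the tangent affine function
of $v$ at $x$. Since $v-\pi$ is subharmonic, for $|k|=\ell\le r_0$ we have
$$
(v-\pi)(x+k)\le2^N\av{|v-\pi|}{B_{2\ell}(x)}
\le C\ell^2\int_0^1\av{|D^2v|}{B_{2t\ell}(x)}\,dt .
$$
So $\mu$ is at most a constant times the maximal function of
$|D^2v|\chi_{B_{0.85}}$. By the maximal theorem and interior $H^2$ estimates,
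\begin{equation}\label{w2}
\|w\|_{L^2(B_{3/4})}\le C\|\Delta u\|_{L^2(B_{0.9})}+C\|u\|_{L^1(B_1)}.
\end{equation}
Since $u$ is superharmonic, $\|\Delta u\|_{L^1(B_{0.9})}\le C\|u\|_{L^1(B_1)}$.
Let $2^*=2N/(N-2)$. We combine \eqref{P}, \eqref{wq} for $q=1$ and \eqref{w2}, and
interpolate $L^2$ between $L^1$ and $L^{2^*}$. For every $\delta>0$ this gives
$$
\|\Delta u\|_{L^{2^*}(B_{1/2})}\le\delta\|\Delta u\|_{L^{2^*}(B_1)}
+C_\delta\|u\|_{L^1(B_1)} .
$$
The constants do not depend on $f$, so this inequality can be rescaled to every ball
contained in $B_1$. The standard absorption lemma (see \cite[Lemma A.4]{cfrs}) and a
covering argument then give $\|\Delta u\|_{L^{2^*}(B_{0.9})}\le C\|u\|_{L^1(B_1)}$.
In view of \eqref{P}, \eqref{wq} and \eqref{w2}, the function $h=Cw^q$ has the
required properties.

If $K$ is constant, we apply this estimate to $u_\la$ in balls compactly contained
in $\Omega$ and pass to a weak limit in $H^1$. The remaining assertions follow from
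Sobolev's inequality and Lemma \ref{size}.\qed

\section{Proof of Theorem \ref{th3}}

We alternate two operations. The first one splits a maximum point of $u$ into many
maxima, placed along a plane of codimension two, and keeps $\Delta u$ almost
constant. The second one makes $-\Delta u$ grow near each new maximum almost at the fastest
rate that stability allows. In the second operation we define the nonlinearity by
prescribing the linearized potential, an idea used for radial solutions by Villegas
\cite{vil}.

Set $H=(N-2)^2/4$ and $\beta_N=N/2-\sqrt{N-1}$, so that $\beta_N(N-\beta_N)=H$. Let
$b=2$ in case (i) and $b=1$ in case (ii). The hypothesis on $d$ reads
$d<(N-2)(1-b/\beta_N)$. We can thus fix $\tau\in(0,1)$ and $\beta\in(0,\beta_N)$ such that
\begin{equation}\label{par}
(N-2)\tau>d,\qquad\gamma:=\beta(1-\tau)>b,\qquad\gamma<2\ \mbox{ in case (ii)}.
\end{equation}
Note that $\beta(N-\beta)<H$ and $2\beta+2\le N$. In this section $C$, and the constants
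implicit in $\asymp$, depend only on $N$ and $\beta$. We put
$$
w_0(s)=\frac1N\int_0^st(1+t^2)^{-\beta/2}\,dt .
$$

\begin{lem}\label{grow}
For $0<\sigma\le1$ there exist a smooth, radially decreasing function $W=W(r)$ on
$\RR^N$ and a smooth, convex, nondecreasing $\theta:\RR\to[0,\infty)$ such that
$F:=-\Delta W=1+\theta(W)$ and:

$(a)$ $\theta=0$ on $(-\infty,W(2)]$, $W\ge-r^2/2N$, and $W=-r^2/2N+\alpha r^{2-N}$ for
$r\ge2$, where $0\le\alpha\le C$;

$(b)$ $\theta'(W(r))\le\beta(N-\beta)/r^2$ and $\sup\theta'\le C\sigma^{-2}$;

$(c)$ $F\asymp(\sigma^2+r^2)^{-\beta/2}$ and $|W|+|W'|\le CF$ for $r\le2$;

$(d)$ $W(r)=W(0)-F(0)\sigma^2w_0(r/\sigma)$ for $r\le1$;

$(e)$ $C^{-1}F(0)\sigma^2\le W(0)\le C(1+\sigma^{2-\beta})\log(2/\sigma)$ for small $\sigma$.
\end{lem}

\noindent{\bf Proof.} The function $\varphi_0=(\sigma^2+r^2)^{-\beta/2}$ solves
$\varphi''+\frac{N+1}r\varphi'+V\varphi=0$ with $V=V_0$, where
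$$
V_0=\frac{\beta(N-\beta)}{\sigma^2+r^2}+\frac{\beta(\beta+2)\sigma^2}{(\sigma^2+r^2)^2}.
$$
This potential is decreasing, and $r^2V_0\le\beta(N-\beta)$ because $2\beta+2\le N$. Fix
a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Let
$\varphi$ be the solution for $V=\chi V_0$ that equals $\varphi_0$ on $[0,1]$. By Sturm
comparison, $\varphi\ge\varphi_0$. For $r\ge2$ we have $\varphi=a+a'r^{-N}$, and
$a>0$ since $\beta<N$. On $[1,\infty)$ the function $\varphi$ depends continuously on
$\sigma\in[0,1]$, so $a\asymp1$ and $|a'|\le C$.

Define $W$ by $W'=-r\varphi/(Na)$ and by requiring that $W+r^2/2N\to0$ at infinity.
Then $F=(N\varphi+r\varphi')/(Na)$, $F'=VW'$, and $F=1$ for $r\ge2$. Hence $F\ge1$, and
$W+r^2/2N$ is superharmonic and nonnegative. The relation $\theta(W(r))=F(r)-1$ defines
$\theta$ on $(-\infty,W(0)]$. It is smooth up to $W(0)$, because $W$ and $F$ are smooth
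functions of $r^2$ and $dW/d(r^2)<0$. It is convex and nondecreasing, because
$\theta'(W(r))=V(r)$. We extend it smoothly and convexly with $\theta'\le2V(0)$.

Properties $(a)$ and $(b)$ are now clear. Properties $(c)$, $(d)$ and the upper bound in
$(e)$ follow from the formula $\varphi=\varphi_0$ on $[0,1]$. Finally, $(a)$ and $(d)$ at
$r=\sigma$ give $W(0)\ge\sigma^2(w_0(1)F(0)-1/2N)$, which implies the lower bound in
$(e)$.\qed

\begin{lem}\label{split}
Let $0<\delta<1$ and $c=\frac\delta8e^{-1/\delta}$. For all small $\rho>0$, set
$$
Z=\{(0,0,\rho k):\ k\in{\mathbb Z}^{N-2},\ |\rho k|\le c\}.
$$
Then there is $w\in C^\infty(\RR^N)$ such that:

$(a)$ $w=w_0(|x|)$ for $|x|\ge\delta$;

$(b)$ $|\Delta w-1|\le C\delta$ and $0\le w\le C\delta^2$ in $B_\delta$;

$(c)$ $w=|x-z|^2/2N$ in $B_{c\rho}(z)$ for each $z\in Z$, and $w\ge c'\rho^2$ outside these
balls, where $c'>0$ does not depend on $\rho$.

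\noindent The same holds with $|x|^2/2N$ in place of $w_0(|x|)$.
\end{lem}

\noindent{\bf Proof.} Let $p_0,p_1$ be nonnegative quadratic forms with
$|\Delta p_i-1|\le C\delta$. Fix a smooth $\chi:\RR\to[0,1]$ with $\chi=0$ on
$(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For $a>0$, the function
\begin{equation}\label{turn}
p_0+\chi\big(\delta\log(a/|x|)\big)(p_1-p_0)
\end{equation}
equals $p_0$ for $|x|\ge a$ and $p_1$ for $|x|\le ae^{-1/\delta}$, and its Laplacian is
$1+O(\delta)$.

Since $w_0(|x|)-|x|^2/2N$ vanishes to fourth order at the origin, we can first cut off this
difference in $B_{\delta/2}$, leaving it unchanged outside $B_\delta$. This changes the
Laplacian by $O(\delta^2)$. Next we use \eqref{turn} with $a=\delta/4$,
$p_0=|x|^2/2N$ and $p_1=p:=(x_1^2+x_2^2)/4$. The resulting function is nonnegative, equals
$p$ in $B_{2c}$, and is positive for $|x|\ge\delta/4$.

We add to it $\delta\rho^2\,\omega({\rm dist}(x,Z)/\rho)\,\zeta(x)$. Here $\omega$ is a fixed
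smooth nondecreasing function, equal to $s^2$ for $0\le s\le1/4$ and constant for
$s\ge1/3$, and $\zeta$ is a cutoff function supported in $B_\delta$ and equal to $1$ in
$B_{\delta/2}$. For small $\rho$ this changes the Laplacian by $O(\delta)$. In each ball
$B_{\rho/4}(z)$, $z\in Z$, we now have the positive definite form
$p(x-z)+\delta|x-z|^2$. We finally use \eqref{turn}, centered at $z$ and with $a=\rho/4$, to
pass from this form to $|x-z|^2/2N$.\qed

\medskip
{\it Step 1. The induction.} Let $\delta>0$ be small, to be fixed in terms of $N$, $\beta$
and $\ep$. Put $\delta_j=2^{-j}\delta$, and let $c_j\le\delta_j^2$ be the constant $c$ of
Lemma \ref{split} for $\delta_j$. We construct finite sets $Z_j$, radii $r_j\le2^{-j}$,
numbers $F_j>0$, functions $u_j\in C^\infty(\overline\Omega)$, and smooth, positive, convex,
nondecreasing functions $f_j$ on $\RR$. With $M_j=\max u_j$ and $S_j=\sup f_j'$, they will
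satisfy:

\smallskip
$(P1)$ the balls $B_{r_j}(z)$, $z\in Z_j$, are disjoint,
$u_j=M_j-F_jr_j^2w_0(|x-z|/r_j)$ in each of them, and $u_j<M_j$ outside $Z_j$;

$(P2)$ $|f_j(M_j)-F_j|\le\delta_jF_j$ and $S_j\le Cr_j^{-2}$.

\smallskip\noindent
We start with $Z_0=\{0\}$, $r_0=F_0=1$, $f_0\equiv1$ and $u_0=(1-|x|^2)/2N$. For $j=0$, the
function $w_0(s)$ is replaced by $s^2/2N$. We write
$$
D_j=\bigcup_{z\in Z_j}B_{\delta_jr_j}(z),\qquad K_j=\frac{-\Delta u_j}{f_j(u_j)} .
$$

Suppose that stage $j$ has been constructed. Let $\rho=\rho_{j+1}$ be very small, and set
$$
R=R_{j+1}=\frac{\rho}{\log(1/\rho)},\qquad r_{j+1}=\rho^{1/\tau},\qquad
\sigma=\frac{r_{j+1}}R .
$$
We shall impose finitely many smallness conditions on $\rho$. The symbol $C_j$ denotes
constants that may depend on the previous stages and on $\delta$, but not on $\rho$.

Take $W,\theta,F$ from Lemma \ref{grow}, and take $w,Z$ from Lemma \ref{split} with the
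parameters $\delta_j$ and $\rho/r_j$. Let $Z_{j+1}=Z_j+r_jZ$. Define $\tilde u=u_j$ outside
$D_j$, and $\tilde u=M_j-F_jr_j^2w((x-z)/r_j)$ in $B_{\delta_jr_j}(z)$ for $z\in Z_j$.
With a fixed cutoff function $\zeta$, supported in $B_1$ and equal to $1$ in $B_{1/2}$, set
$$
u_{j+1}(x)=\tilde u(x)+F_jR^2\sum_{z\in Z_{j+1}}\zeta\Big(\frac{x-z}{c_j\rho}\Big)
\Big[W\Big(\frac{|x-z|}R\Big)+\frac{|x-z|^2}{2NR^2}\Big],
$$
$$
f_{j+1}(t)=f_j(t)+F_j\,\theta\Big(\frac{t-M_j}{F_jR^2}\Big).
$$
In $B_{2R}(z)$, $z\in Z_{j+1}$, we have $u_{j+1}=M_j+F_jR^2W(|x-z|/R)$. Outside these balls,
$u_{j+1}\le M_j+F_jR^2W(2)$ by Lemma \ref{grow}$(a)$, Lemma \ref{split}$(c)$ and $(P1)$, since
$R/\rho\to0$. Hence $f_{j+1}$ and $f_j$, as well as their derivatives, agree at the values
taken by $u_{j+1}$ outside these balls. In particular $K_{j+1}=K_j$ outside $D_j$.

By Lemma \ref{grow}$(d)$, property $(P1)$ holds at stage $j+1$, with
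$$
M_{j+1}=M_j+F_jR^2W(0),\qquad
F_{j+1}=F_jF(0)\asymp F_j\,r_{j+1}^{-\gamma}\log^{-\beta}(1/\rho).
$$
Lemma \ref{grow}$(e)$ gives
\begin{equation}\label{height}
M_{j+1}-M_j\ge C^{-1}F_{j+1}r_{j+1}^2 .
\end{equation}

We claim that
\begin{equation}\label{K}
|K_{j+1}-1|\le C\delta_j\quad\mbox{in }D_j .
\end{equation}
In $D_j$, outside the balls $B_{2R}(z)$, we have
$|u_{j+1}-M_j|\le CF_j\delta_j^2r_j^2$, so $(P2)$ gives
$f_{j+1}(u_{j+1})=F_j(1+O(\delta_j))$. There we also have
$-\Delta u_{j+1}=F_j(1+O(\delta_j))$, because the cutoff $\zeta$ produces a relative error of at most
$C_j(R/\rho)^N$. In $B_{2R}(z)$ we have $-\Delta u_{j+1}=F_jF$, and by Lemma \ref{grow}$(c)$,
$$
|f_{j+1}(u_{j+1})-F_jF|=|f_j(u_{j+1})-F_j|\le F_j\big(\delta_j+CS_jR^2F\big).
$$
Since $F\ge1$, this proves \eqref{K}. Evaluating at $x=z$ and using that $F(0)\to\infty$ as $\rho\to0$, we
also obtain the first part of $(P2)$ at stage $j+1$. The second part follows from
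Lemma \ref{grow}$(b)$, since $S_{j+1}\le S_j+Cr_{j+1}^{-2}$.

Note that $\#Z\asymp(c_jr_j/\rho)^{N-2}$. By \eqref{par}, and since $2\beta<N$, for small $\rho$
we also have
\begin{equation}\label{count}
\frac1{\#Z_{j+1}}\le(c_{j+1}r_{j+1})^d,\qquad
\#Z_{j+1}\,F_{j+1}^2r_{j+1}^N\le C_j\rho^{2-N}R^N\le4^{-j}.
\end{equation}
In case (i) we require in addition that $F_{j+1}r_{j+1}^2\ge1$, which is possible since
$\gamma>2$. In case (ii) we require that $F_{j+1}r_{j+1}\ge j$ and
$M_{j+1}-M_j\le2^{-j}$. This is possible by Lemma \ref{grow}$(e)$, since $1<\gamma<2$.

\smallskip
{\it Step 2. The limit.} Let $T=\lim M_j$. By \eqref{height}, $T=+\infty$ in case (i), while
$T<+\infty$ in case (ii). If $\delta$ is small, \eqref{height} shows that, for $j\ge1$,
$$
u_{j+1}\ge M_j-CF_j\delta_j^2r_j^2\ge M_{j-1}\ \mbox{ in }D_j,\qquad
f_{j+1}=f_j\ \mbox{ on }(-\infty,M_{j-1}].
$$
Thus $f=\lim f_j$ is smooth on $[0,T)$ and satisfies $(f1)$.

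If $t\ge M_j$ and $t=M_j+F_jR^2W(r)$, then $f(t)\ge\frac12F_jF(r)$. By
Lemma \ref{grow}$(c)$ it follows that $\int_{M_j}^{M_{j+1}}dt/f\le CR_{j+1}^2$. Hence
\begin{equation}\label{osgood}
\int_0^T\frac{dt}{f(t)}<+\infty .
\end{equation}
In case (i) this implies $(f2)$, because $f$ is nondecreasing. In case (ii), $(P2)$ gives
$f\ge F_j/2$ on an interval of length $C^{-1}F_jr_j^2$. So
$\int_0^Tf\ge C^{-1}F_j^2r_j^2\to\infty$, which is $(f3)$.

We have $\overline D_{j+1}\subset D_j$, and $\Sigma_0=\bigcap_jD_j$ is a Cantor set. Define
$u=u_j$ and $K=K_j$ outside $D_j$, and $u=T$, $K=1$ on $\Sigma_0$. Then
$u:\overline\Omega\to[0,T]$ is continuous, $\{u=T\}=\Sigma_0$, and $-\Delta u=Kf(u)$
outside $\Sigma_0$. By \eqref{K}, $K$ is continuous and $|K-1|\le C\delta\le\ep$. By
Lemma \ref{grow}$(c)$ and $2\beta<N$ we have $\int_{B_2}F^2\le C$. Therefore
$$
\int_\Omega|\Delta u_{j+1}-\Delta u_j|^2\le C\,\#Z_j\,F_j^2r_j^N\le C4^{-j},
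$$
by \eqref{count}. The same bound shows that $|\Sigma_0|=0$. So $u\in H^2(\Omega)\cap H_0^1(\Omega)$, and
the equation holds almost everywhere in $\Omega$.

\smallskip
{\it Step 3. The dimension.} Let $\nu$ be the probability measure on $\Sigma_0$ that gives
the mass $\nu_j=1/\#Z_j$ to each ball of $D_j$. Consider a ball $B$ of radius
$s\in[c_{j+1}r_{j+1},c_jr_j]$, with $j\ge1$. If $s\le\rho_{j+1}/4$, then $B$ meets at most one ball
of $D_{j+1}$, and $\nu(B)\le\nu_{j+1}\le s^d$ by \eqref{count}. Otherwise $B$ meets at most one ball
of $D_j$ and at most $C(s/\rho_{j+1})^{N-2}$ balls of $D_{j+1}$. Since $d<N-2$, we get
$$
\nu(B)\le C\nu_j\Big(\frac s{c_jr_j}\Big)^{N-2}\le Cs^d .
$$
The mass distribution principle gives $\dimH\Sigma_0\ge d$.

\smallskip
{\it Step 4. Stability.} We show that there is $\kappa<1$ such that
\begin{equation}\label{strict}
\int_\Omega Kf'(u)\xi^2\le\kappa\int_\Omega|\nabla\xi|^2
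\quad\mbox{for all }\xi\in H_0^1(\Omega).
\end{equation}
For $j\ge1$ and $z\in Z_j$, let $A_j(z)=B_{2R_j}(z)\setminus B_{\delta_jr_j}(z)$. These annuli are
pairwise disjoint. By construction and Lemma \ref{grow}$(b)$, outside $\Sigma_0$ we have
\begin{equation}\label{pot}
f'(u)\le\sum_{j\ge1}\sum_{z\in Z_j}
\Big(\frac{\beta(N-\beta)}{|x-z|^2}\,\chi_{A_j(z)}+S_j\,\chi_{B_{\delta_jr_j}(z)}\Big).
\end{equation}
The function $G(x)=\int|x-y|^{2-N}d\nu(y)$ is positive and superharmonic. Testing
$-\Delta G\ge0$ with $\xi^2/G$, after mollification, gives the classical inequality
\begin{equation}\label{hardy}
\frac14\int\frac{|\nabla G|^2}{G^2}\,\xi^2\le\int|\nabla\xi|^2 .
\end{equation}

Let $x\in A_j(z)$. The part of $\nu$ in $B_{\delta_jr_j}(z)$ is supported in
$B_{2\delta_j^2r_j}(z)$. Its contributions to $G$ and $\nabla G$ are therefore
$\nu_j|x-z|^{2-N}$ and the gradient of this function, up to relative errors $O(\delta_j)$.
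The other points of $Z_j$ in the same ball of $D_{j-1}$ lie on an $(N-2)$-dimensional
lattice of mesh $\rho=\rho_j$. The masses around them contribute at most
$C\nu_j\rho^{2-N}\log(1/\rho)$ to $G$, and at most $C\nu_j\rho^{1-N}$ to $|\nabla G|$. The rest of
$\nu$ contributes at most $C_{j-1}\le C'_{j-1}\nu_j\rho^{2-N}$ to both. Recall that
$|x-z|\le2\rho/\log(1/\rho)$ and $N>3$. If $\rho_j$ was chosen small enough, all these terms are
again relative errors $O(\delta_j)$. Hence
$$
\frac{|\nabla G|^2}{4G^2}\ge(1-C\delta)\frac H{|x-z|^2}\quad\mbox{in }A_j(z),
$$
and \eqref{hardy} yields
\begin{equation}\label{annuli}
\sum_{j\ge1}\sum_{z\in Z_j}\int_{A_j(z)}\frac{\xi^2}{|x-z|^2}
\le\frac{1+C\delta}H\int_\Omega|\nabla\xi|^2 .
\end{equation}
For the remaining terms in \eqref{pot}, we use $(P2)$ and Hardy's inequality with a cutoff in
$B_{r_j}(z)$:
$$
S_j\int_{B_{\delta_jr_j}(z)}\xi^2
\le C\delta_j^2\int_{B_{r_j/2}(z)}\frac{\xi^2}{|x-z|^2}
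\le C\delta_j^2\Big(\int_{B_{r_j}(z)}|\nabla\xi|^2+\int_{A_j(z)}\frac{\xi^2}{|x-z|^2}\Big).
$$
Summing over $z$ and $j$ and using \eqref{annuli}, we obtain \eqref{strict} with
$\kappa=\beta(N-\beta)/H+C\delta$. This is less than $1$ for small $\delta$.

\smallskip
{\it Step 5. The function $u$ is the extremal solution.} We argue as in \cite{bcmr,bv}. For
$0<\la<1$, define $\Phi$ by
$$
\int_0^{\Phi(t)}\frac{ds}{f(s)}=\la\int_0^t\frac{ds}{f(s)} .
$$
Then $\Phi(t)\le t$, $\Phi'f=\la f(\Phi)$, $\Phi$ is concave, and $\sup\Phi<T$ by \eqref{osgood}.
Hence $-\Delta\Phi(u)\ge\la Kf(\Phi(u))$ in the weak sense, and monotone iteration gives a regular
solution of $(1)_\la$ below $\Phi(u)$. Thus $\la^*\ge1$, and $u_\la\le u$ for $\la<1$.

Let $v\in H^2(\Omega)\cap H_0^1(\Omega)$ be any solution of the equation with $\la=1$, and put
$\xi=(u-v)^+$. By convexity and \eqref{strict},
$$
\int_\Omega|\nabla\xi|^2=\int_\Omega K\big(f(u)-f(v)\big)\xi
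\le\int_\Omega Kf'(u)\xi^2\le\kappa\int_\Omega|\nabla\xi|^2 ,
$$
so that $u\le v$. In particular $v$ cannot be regular, and therefore $\la^*=1$. Since
$f(u^*)\le f(u)\in L^2(\Omega)$, we may take $v=u^*$, and we find that $u^*=u$ almost everywhere.
At every point, each of these two functions is the limit of its mean values over small balls.
So $u^*=u$ everywhere and $\Sigma=\Sigma_0$. This proves Theorem \ref{th3}.\qed

\end{document}
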